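# Almost Lipschitz recovery of a spacetime from nonlinear waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** An observer creates small sources for the equation $\Box_gu+Bu+Vu+hu^m=f$ near a timelike curve and records the solution there with error $\delta$. We prove that these data determine the surrounding causal diamond and all four coefficients $g,B,V,h$, up to the natural gauge, with error $O(\delta^\theta)$ in $C^k$ for every $\theta<1$ and every $k$. The spacetime is any globally hyperbolic manifold of dimension at least three, and $m\ge2$ is any integer. The estimate fails for $\theta=1$.

## 1. Introduction

### 1.1. Previous results

Kurylev, Lassas and Uhlmann [KLU] proved that exact measurements of a quadratic wave equation near a timelike curve determine the conformal class of a four-dimensional spacetime in the causal diamond of the curve. Other nonlinearities and dimensions were treated in [LUW, FLO]. For a known metric, connections were recovered in [CLOP], potentials in [FeO], and general nonlinearities in [LUW, CLZ2].

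The known stability estimates for these nonlinear problems assume that the metric is given.

* Lassas, Liimatainen, Potenciano-Machado and Tyni [LLPT] recover $h$ from boundary data on a known spacetime, for $m\ge4$, with a small Hölder exponent. See [BKV] for damping and potential terms.
* Chen, Lu and Zhang [CLZ1] recover $h$ and $V$ from local data in Minkowski space, for $m=3$. Their best exponents are $1/45$ for $h$ and $1/24795$ for $V$. They propose the extension to globally hyperbolic manifolds.

For linear equations, with data on a boundary surrounding the unknown region, there is Hölder stability for generic simple time-independent metrics [SU1], uniqueness near the Minkowski metric [ORS], and Lipschitz stability for a potential on a known spacetime foliated by null cones [FiO].

To my knowledge, no stability estimate for the metric was known in the Kurylev–Lassas–Uhlmann problem. We prove one, simultaneously for all coefficients and with the optimal range of Hölder exponents. There is no assumption on conjugate points, cut points or topology, and the two metrics are not assumed to be close.

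### 1.2. Results

Fix integers $d\ge3$, $m\ge2$, $s\ge d$, and put $n=\max(m,3)$. Let $M$ be a $d$-manifold with an auxiliary Riemannian metric, used for norms. Fix a globally hyperbolic metric $g_*$ on $M$, which serves only as an a priori bound on the speed of light. The signature is $(-,+,\dots,+)$.

A *model* on $M$ is a pair $(P,h)$, where
$$P=\Box_g+B+V,\qquad \Box_g=\operatorname{div}_g\nabla .$$
Here $g$ is a Lorentzian metric whose causal vectors are $g_*$-causal, $B$ is a vector field, $V$ is a function, and $h$ is a nowhere vanishing function. All are real and smooth. The metric $g$ is then globally hyperbolic. Models carry the topology of $C^\infty$ convergence on compact sets.

Let $(\tilde M,\tilde g_*)$ be a second such manifold that shares an open subset with $M$. Let $U$ be open and relatively compact in this common subset, and let $\mu:[-1,1]\to U$ be a smooth curve. A pair of models on $M$ and $\tilde M$ is *admissible* if the models agree on $U$ and $\mu$ is future timelike for both. Put
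$$\mathbb D=J^+_g(\mu(-\tfrac12))\cap J^-_g(\mu(\tfrac12)),$$
and define $\tilde{\mathbb D}\subset\tilde M$ likewise. The diamond of any compact timelike arc in $U$ has this form.

For small $f\in C_c^\infty(U)$, let $Lf=u|_U$, where $u$ is the retarded solution of $Pu+hu^m=f$.

A *gauge transformation* consists of a diffeomorphism $\Phi$ and positive functions $a,b$. It acts by
$$(\tilde P,\tilde h)\mapsto\big(a(\Phi^*\tilde P)b,\ ab^m\Phi^*\tilde h\big).$$
It is *trivial* on a set if $\Phi=\mathrm{id}$ and $a=b=1$ there. Gauge transformations that are trivial on $U$ do not change the data.

Fix a compact set $\mathcal K$ of admissible pairs, and fix $\varepsilon>0$ small enough for the forward problem (§2.1).

**Theorem 1.** *Let $0<\theta<1$, $k\ge0$ and $U_0\Subset U$. There are $C,\delta_0>0$ and a neighbourhood $\mathcal N$ of $\mathcal K$ among admissible pairs with the following property. Suppose that a pair in $\mathcal N$ satisfies, for some $0<\delta\le\delta_0$,*
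$$\|Lf-\tilde Lf\|_{L^2(U)}\le\delta\quad\text{for all real } f\in C_c^\infty(U)\text{ with }\|f\|_{C^s}\le\varepsilon. \tag{1.1}$$
*Then there are open sets $\Omega\supset\mathbb D$ and $\tilde\Omega\supset\tilde{\mathbb D}$, a diffeomorphism $\Phi:\Omega\to\tilde\Omega$, and smooth $a,b>0$ on $\Omega$ such that*
$$\|a(\Phi^*\tilde P)b-P\|_{C^k(\Omega)}+\|ab^m\Phi^*\tilde h-h\|_{C^k(\Omega)}\le C\delta^\theta. \tag{1.2}$$
*The gauge is trivial on $U_0\cap\Omega$, and $\Phi^{\pm1},\log a,\log b$ are bounded by $C$ in $C^k$.*

The norm of an operator means the norm of its coefficients. Since the estimate holds on a neighbourhood of $\mathcal K$, only finitely many derivatives of the coefficients matter for given $\theta$ and $k$. The constants come from a compactness argument and are not explicit.

**Corollary 2.** *Assume the hypotheses of Theorem 1.*

*(a) If $B=\tilde B=0$, $h=\tilde h=1$ and $m\ne\frac{d+2}{d-2}$, then*
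$$\|\Phi^*\tilde g-g\|_{C^k(\Omega)}+\|\Phi^*\tilde V-V\|_{C^k(\Omega)}\le C\delta^\theta .$$

*(b) If $M=\tilde M$, $g=\tilde g$ and $B=\tilde B$, then*
$$\|\tilde V-V\|_{C^k(\Omega)}+\|\tilde h-h\|_{C^k(\Omega)}\le C\delta^\theta.$$

The power excluded in (a) is the conformally invariant one. Part (b) raises both exponents of [CLZ1] to any number below one, on any globally hyperbolic spacetime.

**Corollary 3 (finitely many measurements).** *There are $\psi_1,\psi_2,\dots\in C_c^\infty(U)$, independent of the unknown coefficients, with the following property for every integer $K\ge1$. Replace (1.1) by the assumption that the numbers*
$$\int\psi_{i_0}\,L\big(\tfrac jN(\psi_{i_1}+\dots+\psi_{i_r})\big)\,dV_g,\qquad 1\le r\le n,\quad 1\le j,i_0,\dots,i_r\le N,$$
*agree within $\delta$ for the two models. Then Theorem 1 holds with $\delta+N^{-K}$ in place of $\delta$, with constants depending on $K$.*

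**Proposition 4 (sharpness).** *With $\theta=1$, Theorem 1 fails for $k=2$, and Corollary 2(b) fails for $k=0$.*

### 1.3. Method

Higher order linearization and the layer-by-layer argument of §4 originate in [KLU]. The use of three incoming waves follows [CLOP], and Lemma 6 is a version of the three-to-one scattering relation of [FLO]. Reading $V$ from a subleading amplitude is as in [FeO, CLZ1]. Interpolation is used as in [SU2].

The cited nonlinear stability proofs balance noise against the first neglected term of an asymptotic expansion. We use the whole expansion. At the low frequencies $\lambda\sim\delta^{-\eta}$, with $\eta$ arbitrarily small, this determines every coefficient almost to accuracy $\delta$ (Lemma 8). The coefficients locate intersections of light rays far more precisely than a wavelength, which gives $\Phi$. The potential is isolated by an exact identity among five incoming directions, so no degenerating limit of rays is needed.

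## 2. Preliminaries

### 2.1. The multilinear form

Let $t$ be a Cauchy temporal function for $g_*$ [BS]. Let $G$ be the retarded Green operator of $P$ [BGP], and $G^*$ its transpose with respect to $dV_g$. Energy estimates bound $G$ and $G^*$ from $H^d_{\rm comp}$ to $H^d_{\rm loc}$, locally uniformly in the model.

Take $t_1>\max_{\bar U}t$. The functions in $H^d(\{t<t_1\})$ supported in $J^+_{g_*}(\bar U)$ form a Banach algebra. In it, $u=Gf-G(hu^m)$ is solved by contraction. For small $\varepsilon$ the solution is bounded and holomorphic in $f$ for $\|f\|_{C^s}<2\varepsilon$, uniformly near $\mathcal K$.

Put $u_0=G^*f_0$ and $u_j=Gf_j$ for $j\ge1$. Up to a nonzero constant, the term of degree $n$ in $f\mapsto\int f_0\,Lf\,dV_g$ polarizes to the complex multilinear form
$$T(f_0,\dots,f_n)=\begin{cases}\displaystyle\int hu_0u_1\cdots u_m\,dV_g,&m\ge3,\\[6pt] \displaystyle\sum_{\rm cyclic}\int hu_0u_1\,G(hu_2u_3)\,dV_g,&m=2.\end{cases}$$
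The cyclic sum is over the indices $1,2,3$.

We will repeatedly use the interpolation inequality, on intervals or balls,
$$\|F\|_{C^k}\le C\|F\|_{C^0}^{1-k/N}\|F\|_{C^N}^{k/N}. \tag{2.1}$$
Apply it on $[0,1]$ to $F(z)=\int f_0\,(L-\tilde L)(zf)\,dV_g$, whose derivatives are bounded by Cauchy's estimates. After polarization, (1.1) implies
$$|(T-\tilde T)(f_0,\dots,f_n)|\le\delta\prod_j\|f_j\|_{C^s},\qquad f_j\in C_c^\infty(U), \tag{2.2}$$
with $\delta$ replaced by $C_{\theta'}\delta^{\theta'}$ for any $\theta'<1$. It therefore suffices to prove the results under hypothesis (2.2), for an arbitrary fixed $s$.

### 2.2. Null segments

A *segment* is a compact piece of a future-directed null geodesic. It is *regular* if it extends beyond both ends to an achronal segment. A point with a null direction counts as a regular segment. We use the following standard facts about globally hyperbolic spacetimes; see [BEE, Chapters 3 and 9] and [KLU, §2].

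**(G1)** Regularity is an open condition. A proper subsegment of an achronal segment is regular. A regular segment has no conjugate points and is the only causal curve joining its endpoints. In particular, it meets any other null geodesic at most once.

**(G2)** Two distinct null geodesics have finitely many common points in a compact set. If $g_\nu\to g$ are metrics of models, $x_\nu\to x$, $y_\nu\to y$, and $x_\nu\le y_\nu$ for $g_\nu$, then $x\le y$ for $g$. Indeed, the connecting curves, parametrized by $t$, are uniformly Lipschitz in a compact $g_*$-diamond, and a limit curve is causal by convexity of the cones.

**(G3)** Put $D_r=I^+(\mu(r))\cap I^-(\mu(1))$ and $D=D_{-1}$. For $q\in D$ let
$$r^-(q)=\max\{r:\mu(r)\le q\},\qquad r^+(q)=\min\{r:q\le\mu(r)\}.$$
These numbers lie in $(-1,1)$. If $q\notin\mu$, achronal segments join $\mu(r^-(q))$ to $q$, and $q$ to $\mu(r^+(q))$.

An *incoming* segment at $q$ is a regular segment of positive length from a point of $U$ to $q$. An *outgoing* segment goes from $q$ to a point of $U$. The endpoint other than $q$ is called the *base*. By (G1) and (G3), every $q\in D$ has incoming and outgoing segments, in open sets of directions, based arbitrarily near $\mu(r^-(q))$ and $\mu(r^+(q))$ respectively.

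We also need some linear algebra. Three pairwise nonparallel null vectors are linearly independent. A quadratic form that vanishes on an open piece of the null cone is a multiple of $g$.

Let $X_0,X_1$ be future null vectors with $g(X_0,X_1)=-\frac12$, and let $Z$ be a unit vector orthogonal to both. Then $X(r)=X_1+rZ+r^2X_0$ is null. For distinct $r_1,r_2,r_3$, the second divided difference gives
$$\sum_{j=1}^3\frac{X(r_j)}{\pi_j}=X_0,\qquad \pi_j=\prod_{i\ne j}(r_j-r_i). \tag{2.3}$$
Every null direction other than those of $X_0,X_1$ is the direction of $X(r)$ for a unique $Z$ and $r>0$, which depend continuously on the data.

Put $\ell_0=\ell_1=\ell_2=1$ and $\ell_3=n-2$. A *configuration* at $q$ consists of:

* an outgoing segment $\sigma_0$ and incoming segments $\sigma_1,\sigma_2,\sigma_3$, with four distinct directions at $q$;
* nonzero covectors $\xi_j\in T_q^*M$ with $\xi_j^\sharp$ tangent to $\sigma_j$ and $\sum_j\ell_j\xi_j=0$.

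By (2.3) and (G1), any $\sigma_0,\sigma_1,\sigma_2$ with distinct directions can be completed to a configuration. One takes $\sigma_3$ close to $\sigma_1$, with direction $X(r)$ for any small $r\neq0$.

## 3. The interaction of four waves

Fix a model and a configuration with bases $x_j$. Extend each $\sigma_j$ slightly through $q$ to a new endpoint $q_j$, keeping it regular. By (G1), any two extended segments meet only at $q$.

**Phases.** Near each extended segment there is a real function $\varphi_j$ with
$$g(d\varphi_j,d\varphi_j)=0,\qquad d\varphi_j(q)=\xi_j.$$
To see this, take a timelike curve $\beta(r)$ crossing a regular extension just before the segment. The future light cones of the points $\beta(r)$ foliate a neighbourhood of the segment. Indeed, there are no conjugate points, and the Jacobi field obtained by moving the vertex has constant nonzero scalar product with the tangent of the segment. Take $\varphi_j$ to be a suitable multiple of $r$.

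The function $S=\sum_j\ell_j\varphi_j$ is critical at $q$, and we can make this critical point nondegenerate. Replace $\varphi_j$ by the solution of the eikonal equation with data $\varphi_j+\epsilon|y|^2$ on a transversal hypersurface through $q$, where $y$ are coordinates centred at $q$. For small $\epsilon$ it is smooth near the whole segment. Since $\nabla^2\varphi_j(\nabla\varphi_j,\cdot)=0$, its Hessian at $q$ changes by $\epsilon K_j$, where $K_j\ge0$ has kernel $\mathbb R\xi_j^\sharp$. The form $\sum\ell_jK_j$ is positive definite, so all small $\epsilon\ne0$ work.

**Amplitudes.** We have
$$P(e^{i\lambda\varphi}\alpha)=e^{i\lambda\varphi}\big((i\lambda)^2g(d\varphi,d\varphi)+i\lambda\mathcal L_\varphi+P\big)\alpha,\qquad \mathcal L_\varphi=2\nabla\varphi+(\Box_g\varphi+B\varphi).$$
Let $\Sigma_j\subset U$ be a small hypersurface through $x_j$ transversal to $\sigma_j$. Choose $\alpha_j\in C_c^\infty(\Sigma_j)$ with small support and $\alpha_j(x_j)\ne0$. Solve
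$$\mathcal L_{\varphi_j}\alpha_{j,0}=0,\qquad \mathcal L_{\varphi_j}\alpha_{j,k+1}=-P\alpha_{j,k}, \tag{3.1}$$
with $\alpha_{j,0}=\alpha_j$ and $\alpha_{j,k+1}=0$ on $\Sigma_j$. For $j=0$ use the transpose $P^*$ throughout. The amplitudes are supported in thin tubes around the rays.

Let $\chi_j$ be a cutoff along the tube that equals one except near $x_j$ and $q_j$, where it drops to zero. For $\lambda\ge1$ put
$$w_j=\chi_je^{i\lambda\varphi_j}\sum_{k\le N}(i\lambda)^{-k}\alpha_{j,k}.$$
Then $Pw_j=f_j+f_j'+E_j$, where $f_j$ and $f_j'$ are the commutator terms near $x_j$ and $q_j$. Moreover,
$$\|f_j\|_{C^s}\le C_N\lambda^{s+1},\qquad \|E_j\|_{H^d}\le C_N\lambda^{d-N}. \tag{3.2}$$
The exponent $s+1$ does not depend on $N$. The source $f_j$ depends only on $\chi_j$, the data on $\Sigma_j$, and the coefficients in $U$.

Set $\kappa=0$ and $H=h$ if $m\ge3$. If $m=2$, set
$$\kappa=1,\qquad H=h^2\sum_{1\le i<j\le3}\frac1{2g(d\varphi_i,d\varphi_j)}.$$
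In the second case the three denominators $z_1,z_2,z_3$ at $q$ are nonzero. Their sum is zero, because $\xi_1+\xi_2+\xi_3$ is null. Hence $\sum 1/z_i=-\sum z_i^2/(2z_1z_2z_3)\ne0$. In both cases $H(q)\ne0$.

**Lemma 5.** *If the supports above are small enough, then for each $K$ and all large $N$,*
$$\lambda^{2\kappa+d/2}\,T(f_0,f_1,f_2,f_3,\dots,f_3)=e^{i\lambda\tau}\sum_{k<K}c_k\lambda^{-k}+O(\lambda^{-K}). \tag{3.3}$$
*Here $\tau=S(q)$. The $c_k$ are independent of $N$ and are computed from the coefficients near the segments. In particular,*
$$c_0=\gamma H(q)\prod_j\alpha_{j,0}(q)^{\ell_j}\ne0, \tag{3.4}$$
*where $\gamma$ depends only on $S$ and $g$. If a change of $V$ changes each $\alpha_{j,1}$ by $R_j\alpha_{j,0}$, then it changes $c_1$ by*
$$-ic_0\sum_j\ell_jR_j(q). \tag{3.5}$$
*The expansion is uniform along sequences of models and eikonal phases converging to the given ones, with $q$ replaced by the nearby critical point of $S$.*

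*Proof.* For $j\ge1$ we have $q_j\notin J^-(x_0)$. Otherwise the path $q\to q_j\to x_0$ would be a second causal curve joining the ends of $\sigma_0$. Also $q\notin J^-(q_0)$. By (G2), these statements persist for nearby points and metrics.

We can therefore choose a neighbourhood $O$ of $q$, and then the supports, so that:

* $Gf_j'=0$ on $J^-(\operatorname{supp}f_0)$ for $j\ge1$, and $G^*f_0'=0$ on $O$;
* $w_iw_j$ is supported in $O$ for $i\ne j$, and the cutoffs equal one there;
* $q$ is the only critical point of $S$ in $\bar O$, and $g(d\varphi_i,d\varphi_j)\ne0$ there for $i\neq j$.

The function $u_0$ is supported in the past set $J^-(\operatorname{supp}f_0)$. On that set, $u_j=w_j-GE_j$ for $j\ge1$. So we may replace these $u_j$ by $w_j$ in $T$, with error $O(\lambda^{C-N})$, where $C$ is independent of $N$.

If $m=2$, write $hw_iw_j=e^{i\lambda\psi}\sum_k(i\lambda)^{-k}b_k$ with $\psi=\varphi_i+\varphi_j$. Define $e_k$, supported in $O$, by
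$$g(d\psi,d\psi)e_k=b_k-\mathcal L_\psi e_{k-1}-Pe_{k-2},\qquad e_{-1}=e_{-2}=0.$$
Then $G(hw_iw_j)=e^{i\lambda\psi}\sum_{k\le N}(i\lambda)^{-k-2}e_k+O(\lambda^{C-N})$. The potential enters $e_0,e_1$ only through $b_1$.

In all cases the main integrand is now supported in $O$, where we may replace $u_0$ by $w_0$. We obtain
$$T=(i\lambda)^{-2\kappa}\int e^{i\lambda S}\sum_{k\le N}(i\lambda)^{-k}A_k\,dV_g+O(\lambda^{C-N}),\qquad A_0=H\prod_j\alpha_{j,0}^{\ell_j}. \tag{3.6}$$
A change of $V$ leaves $A_0$ fixed and changes $A_1$ by $A_0\sum\ell_jR_j$. Stationary phase with uniform remainder [H, Theorem 7.7.5] gives all the assertions. ∎

## 4. Exact data determine the conformal class

In this section we fix an admissible pair with $T=\tilde T$.

The *shadow* $\tilde\sigma$ of an incoming segment $\sigma$ is the future-inextendible $\tilde g$-geodesic that starts at the base of $\sigma$ with the same tangent. For an outgoing segment we use the past-inextendible geodesic.

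A $\tilde g$-geodesic meets $U$ in countably many arcs. Each arc is part of a $g$-geodesic, and a null geodesic passes through $q$ at most once. Hence:

**(G4)** A given $\tilde g$-geodesic carries the shadows of segments at $q$ in only countably many directions.

**Lemma 6.** *If $\sigma_1,\sigma_2$ are incoming and $\sigma_0$ is outgoing at $q$, then $\tilde\sigma_0\cap\tilde\sigma_1\cap\tilde\sigma_2\ne\emptyset$. If $q\in U$, this also holds for segments reduced to the point $q$.*

*Proof.* Common points lie in the compact set $Q=\tilde J^+(\bar U)\cap\tilde J^-(\bar U)$, so the conclusion passes to limits. By (G4) we may therefore assume that the segments belong to a configuration whose four shadows lie on distinct geodesics.

Suppose that these four shadows have no common point. Take the sources of §3. We show that $\tilde T=O(\lambda^{-\infty})$ for them, which contradicts Lemma 5.

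Write $v_\lambda\in\mathcal O(\Gamma)$ if $\lambda^Av_\lambda\to0$ in Hörmander's space $\mathcal D'_\Gamma$ for every $A$. Such a family is $O(\lambda^{-\infty})$ in $C^\infty$ away from the projection of $\Gamma$. By nonstationary phase, $f_j$ has this property for the cone generated by $d\varphi_j$ over its support.

The wave front relation of $\tilde G$ is contained in the union of the diagonal and the future-directed null bicharacteristic relation [DH, §6.5]. Kernel operators and products are sequentially continuous in the spaces $\mathcal D'_\Gamma$ under the usual wave front conditions [H, §8.2]. Thus $\tilde u_j\in\mathcal O(\Gamma_j)$, where $\Gamma_j$ is the future flow-out of that cone, or the past flow-out if $j=0$.

Cut off $\tilde h$ outside a compact neighbourhood $Q'$ of $Q$. This does not change $\tilde T$. If the sources have small enough supports, then over each point of $Q'$ at most three of the $\Gamma_j$ are present, and covectors from different $\Gamma_j$ are nonparallel.

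For $m\ge3$, near every point one factor in $\tilde T$ is $O(\lambda^{-\infty})$, and the others grow polynomially. This proves the claim.

For $m=2$, the cone $\Gamma_2+\Gamma_3$ contains no null covectors over $Q'$, so
$$\tilde G(\tilde h\tilde u_2\tilde u_3)\in\mathcal O\big(\Gamma_2\cup\Gamma_3\cup(\Gamma_2+\Gamma_3)|_{Q'}\big).$$
A sum of at most three pairwise nonparallel null covectors is nonzero. The product with $\tilde h\tilde u_0\tilde u_1$ therefore satisfies the wave front condition, and its integral is $O(\lambda^{-\infty})$. The other two cyclic terms are treated in the same way. ∎

**Proposition 7.** *There is a conformal diffeomorphism $\Psi:D\to\tilde D$ that equals the identity on $U\cap D$.*

*Proof.* Let $\mathsf H(r)$ be the statement that there is a conformal diffeomorphism $\Psi:D_r\to\tilde D_r$ equal to the identity near $\mu((r,1))$.

By strong causality, small diamonds with tips on $\mu$ lie in $U$ and are the same for both metrics. So $\mathsf H(r)$ holds for $r$ near $1$. In dimension at least three, conformal maps of a connected manifold that agree on an open set agree everywhere [K, Chapter IV]. The sets $D_r$ are connected by (G3). Hence $\mathsf H(r)$ passes to decreasing limits. To obtain $\mathsf H(-1)$, it remains to show that $\mathsf H(r)$, with $r>-1$, implies $\mathsf H(r-\epsilon)$ for some $\epsilon>0$.

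*Step 1: a thin layer.* Let $\Delta=I^+(\mu(r-\eta))\cap I^-(\mu(r+\eta))\Subset U$ be a small common diamond. It is causally convex for both metrics. Flow the normalized future null vectors at $\mu(r)$ for a small fixed positive time, staying over $\Delta$. Let $\mathcal V$ be a small open neighbourhood of the resulting compact set, among null vectors over $\Delta$. If $\mathcal V$ and $\epsilon<\eta$ are small, the following holds in both spacetimes:

$(*)$ A segment that starts in $\mathcal V$ and ends in $E=J^-(\mu(1))\setminus I^+(\mu(r+\epsilon))$ is regular.

Otherwise a sequence of nonregular segments would converge to a proper subsegment of an achronal segment from $\mu(r)$, contrary to (G1).

Decrease $\epsilon$ so that the flowed normalized vectors from $\mu([r-\epsilon,r+\epsilon])$ also lie in $\mathcal V$. Put
$$\Lambda=D_{r-\epsilon}\setminus J^+(\mu(r+\epsilon))\subset E .$$
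Causal convexity gives $\Lambda\cap\Delta=\tilde\Lambda\cap\Delta$.

For $q\in\Lambda\setminus\Delta$, let $\mathcal I(q)$ be the set of segments from $\mathcal V$ to $q$. They are incoming by $(*)$. Their directions at $q$ form an open set, which is nonempty by (G3). Different directions give shadows on different geodesics, by causal convexity of $\Delta$. By $(*)$, two such shadows meet at most once in $\tilde E$.

*Step 2: all shadows of $\mathcal I(q)$ pass through one point of $\tilde\Lambda\setminus\Delta$.* Take $\sigma_1,\sigma_2\in\mathcal I(q)$ with different directions. The set $F=\tilde\sigma_1\cap\tilde\sigma_2\cap\tilde J^-(\mu(1))$ is finite.

Since $q\notin\Delta$, we have $r^+(q)>r$. So there is an open set of directions of outgoing segments $\sigma_0$ based where $\Psi=\mathrm{id}$. For each of them, Lemma 6 gives $p\in F\cap\tilde\sigma_0$, and $p\in\tilde I^-(\mu(1))$.

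Suppose $p\in\tilde J^+(\mu(r+\epsilon))$. The part of $\tilde\sigma_0$ after $p$ then lies in $\tilde D_r$. So $\Psi^{-1}(p)$ lies on $\sigma_0$ or its past extension, and it lies in $J^+(\mu(r+\epsilon))$. As $q\notin J^+(\mu(r+\epsilon))$, we get $\Psi^{-1}(p)\in\sigma_0\setminus\{q\}$. By (G1), each $p\in F$ allows this for at most one direction.

Hence $F\cap\tilde E$ consists of a single point $p_{12}$, which belongs to $\tilde I^-(\mu(1))\setminus\tilde J^+(\mu(r+\epsilon))$. It lies on $\tilde\sigma_0$ for all but finitely many directions.

For a third direction $\sigma_3\in\mathcal I(q)$, both $p_{12}$ and $p_{13}$ lie on $\tilde\sigma_1\cap\tilde E$ and on a common $\tilde\sigma_0$. By (G4) we can take $\tilde\sigma_0$ on a different geodesic from $\tilde\sigma_1$. Then $(*)$ gives $p_{12}=p_{13}$. So the point is independent of the pair; call it $\Theta(q)$.

Choosing $\sigma_1$ on a ray from $\mu(r^-(q))$ shows that $\Theta(q)\in\tilde\Lambda$. Finally $\Theta(q)\notin\Delta$, since otherwise $\sigma_1,\sigma_2$ would meet in $\Delta$ as well as at $q$.

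*Step 3: gluing.* Put $\Theta=\mathrm{id}$ on $\Lambda\cap\Delta$. Now, for every $y\in\Lambda$, the point $\Theta(y)$ lies on the shadow of every segment from $\mathcal V$ to $y$. Exchanging the two models gives an inverse map, by the uniqueness of intersections in $E$.

Near $q\in\Lambda\setminus\Delta$, choose two such segments $\sigma_1(y),\sigma_2(y)$ depending smoothly on $y$, with different directions. Any limit point of $\Theta(y)$ as $y\to q$ lies in the closed set $\tilde E$ and on both limiting shadows. So $\Theta$ is continuous. The shadows cross nontangentially, so the squared coordinate distance between their points has a nondegenerate minimum at the crossing. By the implicit function theorem $\Theta$ is smooth, and by symmetry it is a diffeomorphism.

Near $q$, the map $\Theta$ sends each segment of $\mathcal I(q)$ into a null geodesic. So $\Theta^*\tilde g$ vanishes on an open piece of the null cone at $q$, and $\Theta$ is conformal.

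The overlap $\Lambda\cap D_r=\{r<r^-<r+\epsilon\}$ is connected by (G3). Both $\Theta$ and $\Psi$ are the identity near $\mu$ there, so they agree on the overlap. The same holds for their inverses. They glue to give $\mathsf H(r-\epsilon)$.

*Step 4: $\Psi=\mathrm{id}$ on $U\cap D$.* Let $q\in U\cap D$. Apply Lemma 6 with $\sigma_0$ reduced to $q$, and with $\sigma_1,\sigma_2$ of different directions based near $\mu$. Their shadows first meet at $\Psi(q)$. Hence $\Psi(q)\le q$ in $\tilde M$.

Next take $\sigma_1,\sigma_2$ reduced to $q$, with different directions, and define the finite set $F$ as above. Choose $\sigma_0$ based near $\mu$ so that $\Psi(\sigma_0\setminus\{q\})$ misses $F$. Lemma 6 gives $q\le\Psi(q)$ in $\tilde M$. By causality, $\Psi(q)=q$. ∎

## 5. Recovering the expansion from noisy data

Throughout §§5–7 we consider a sequence of admissible pairs, indexed by $\nu$, that converges to a pair in $\mathcal K$ and satisfies (2.2) with $0<\delta_\nu\to0$.

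The limit pair has $T=\tilde T$. We use its map $\Psi$ to identify $\tilde D$ with $D$, where these are the diamonds of the limit metrics. Both sequences of models now live on $D$, agree on $U\cap D$, and have conformal limit metrics. Since $D$ and $\tilde D$ are causally convex, a segment in $D$ is regular for one limit metric exactly when it is regular for the other.

**Conventions.** We suppress $\nu$. Coefficients, maps, points and segments are convergent sequences, in $C^\infty$ on compact sets where applicable. An object on $D$ need only be defined on each compact set for large $\nu$. We write
$$X\approx Y\quad\text{if}\quad |X-Y|=O(\delta^\theta)\text{ for every }\theta<1,$$
locally uniformly in the case of functions. Two remarks are used throughout.

1. By (2.1), the relation $\approx$ between convergent sequences of smooth functions can be differentiated.
2. All our arguments apply to subsequences. So, to prove $F\approx0$ locally uniformly, it suffices to prove $F(q)\approx0$ for every convergent sequence $q$.

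**Lemma 8.** *Let $\tau,\tilde\tau$ be real sequences. Let $c_k,\tilde c_k$ be bounded sequences for each $k$, with $|c_0|$ bounded below. Suppose that for a fixed $R\geq 0$, every $K$ and all $\lambda\ge1$,*
$$\Big|e^{i\lambda\tau}\sum_{k<K}c_k\lambda^{-k}-e^{i\lambda\tilde\tau}\sum_{k<K}\tilde c_k\lambda^{-k}\Big|\le C_K(\delta\lambda^R+\lambda^{-K}).$$
*Then $\tau\approx\tilde\tau$ and $c_k\approx\tilde c_k$ for every $k$.*

*Proof.* Fix $K$, and put $\lambda_0=\delta^{-1/(R+K)}$ and $y=\lambda_0(\tau-\tilde\tau)$. Take $\lambda=\lambda_0x$ with $1\le x\le K+1$, and multiply by $x^{K-1}$. This gives
$$e^{iyx}Q(x)-\tilde Q(x)=O(\lambda_0^{-K}),\qquad Q(x)=\sum_{k<K}c_k\lambda_0^{-k}x^{K-1-k},$$
with $\tilde Q$ defined likewise. In particular $c_0e^{iyx}-\tilde c_0\to0$ uniformly on the interval, which forces $y\to0$.

Take the $K$-th finite difference at the nodes $1,\dots,K+1$. It annihilates $Q$ and $\tilde Q$. Since $e^{iyx}Q=Q+iyxQ+O(y^2)$, we obtain
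$$iK!\,c_0\,y+O(y^2)=O(\lambda_0^{-K}).$$
Hence $y=O(\lambda_0^{-K})$, and then $Q-\tilde Q=O(\lambda_0^{-K})$. Comparing coefficients gives $c_k-\tilde c_k=O(\delta^{(K-k)/(R+K)})$. Since $K$ is arbitrary, the lemma follows. ∎

A *moving segment* is a sequence of $g_\nu$-segments that converges to an incoming or outgoing segment in $D$ for the limit metric. *Moving configurations* are defined in the same way. Directions are called distinct if their limits are distinct. From now on, shadows are cut off slightly beyond the limit of $q$. They converge to a slight extension of the limit segment.

Given a moving configuration, choose phases $\varphi_j$ for its limit as in §3. Follow the $g_\nu$-bicharacteristic through $(q,\xi_j)$ to $\Sigma_j$. Add to $\varphi_j|_{\Sigma_j}$ a linear function, tending to zero, so that its differential at the arrival point is the restriction of the arriving covector.

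Solve the eikonal equations of both $g_\nu$ and $\tilde g_\nu$ with these same data. By the method of characteristics, both solutions converge to $\varphi_j$ on a fixed neighbourhood of the extended segment, and they agree near $x_j$. The total phase of the first model is critical at $q$. That of the second has a critical point $\tilde q$ with the same limit. Use the same $\alpha_j$ and $\chi_j$ for both models.

**Proposition 9.** *For every moving configuration, $c_k\approx\tilde c_k$ for all $k$, and $\operatorname{dist}(\tilde q,\tilde\sigma_j)\approx0$ for $j=0,1,2,3$.*

*Proof.* The sources $f_j$ are identical for the two models. By (2.2), (3.2) and (3.3), Lemma 8 applies with $R=(n+1)(s+1)+2\kappa+d/2$. This gives the first claim.

Let $p_j\in\Sigma_j$ be the foot of the $j$-th characteristic through $q$ in the first model. Let $\tilde p_j$ be the foot of the one through $\tilde q$ in the second model. Multiply $\alpha_j$ by $e^y$, where $y$ is a coordinate on $\Sigma_j$. By (3.1) and (3.4), this multiplies $c_0$ by $e^{\ell_jy(p_j)}$ and $\tilde c_0$ by $e^{\ell_jy(\tilde p_j)}$.

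The first claim holds for both choices of amplitude, so $p_j\approx\tilde p_j$. The $\tilde g$-characteristic from $p_j$ runs along $\tilde\sigma_j$, and the one from $\tilde p_j$ passes through $\tilde q$. Smooth dependence on initial data finishes the proof. ∎

## 6. The metric

Enlarge $U_0$ so that it contains $\mu$, and choose $U_1$ with $U_0\Subset U_1\Subset U$.

**Proposition 10.** *There are maps $\Phi\to\mathrm{id}$ on $D$ and functions $\omega$ with a positive limit such that $\Phi^*\tilde g\approx\omega g$. On $U_1\cap D$ we have $\Phi=\mathrm{id}$ and $\omega=1$.*

*Proof.* We use the following elementary observation.

$(**)$ Suppose two sequences of points have the same limit as $q$. If both lie at distance $\approx0$ from the shadows of two moving segments at $q$ with distinct directions, then the two sequences are $\approx$ each other.

*Local maps.* Near any point of $D$, choose two convergent smooth families $\sigma_1(y),\sigma_2(y)$ of moving incoming segments at $y$, with distinct directions. In fixed coordinates, let $\Phi_{\rm loc}(y)$ be the point of $\tilde\sigma_1(y)$ near $y$ that is closest to $\tilde\sigma_2(y)$. In the limit the two curves cross nontangentially at $y$. By the implicit function theorem, $\Phi_{\rm loc}$ is smooth and converges to the identity in $C^\infty$.

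We claim that, for every moving segment $\sigma$ at a point $q$ of its domain,
$$\operatorname{dist}(\Phi_{\rm loc}(q),\tilde\sigma)\approx0. \tag{6.1}$$

First let $\sigma$ be outgoing, with direction distinct from those of $\sigma_1(q),\sigma_2(q)$. Complete these three segments to a moving configuration. Proposition 9 gives a point $\tilde q$ at distance $\approx0$ from all three shadows. In particular the distance between $\tilde\sigma_1(q)$ and $\tilde\sigma_2(q)$ is $\approx0$, so (6.1) holds for $\sigma_1(q)$ and $\sigma_2(q)$. By $(**)$, $\Phi_{\rm loc}(q)\approx\tilde q$, which gives (6.1) for $\sigma$.

Given two local maps, choose two outgoing segments whose directions are distinct from each other and from all four defining directions. By $(**)$, the two maps are $\approx$ on their overlap.

Any incoming segment is a defining segment of some local map. Any outgoing segment has direction distinct from the defining directions of some local map. So (6.1) holds in general.

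*Gluing.* On $U\cap D$, the local maps built from short segments are the identity. Take a locally finite cover of $D$ by $U\cap D$ and by domains of local maps that avoid $\bar U_1$. Embed $D$ in a Euclidean space, average the local maps with a subordinate partition of unity, and project back using a tubular neighbourhood. The resulting map $\Phi$ converges to the identity and equals it on $U_1\cap D$. It is $\approx$ each local map, so it satisfies (6.1).

*Conformality.* Let $\sigma(r)$ be a moving incoming segment with tangent $X$ at $q$, extended slightly. Apply (6.1) to the points $\sigma(r)$ near $q$. In convergent coordinates that straighten $\tilde\sigma$, the transversal components of $\Phi(\sigma(r))$ are $\approx0$. Differentiating in $r$ gives
$$(\Phi^*\tilde g)(X,X)\approx0.$$

The limits of such vectors $X$ fill an open piece of the null cone. Choose $d(d+1)/2-1$ of them whose evaluation functionals on quadratic forms are linearly independent in the limit. For large $\nu$ these functionals are uniformly independent, and their common kernel is $\mathbb Rg$. Therefore $\Phi^*\tilde g\approx\omega g$ with $\omega=\frac1d\operatorname{tr}_g\Phi^*\tilde g$. ∎

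## 7. The remaining coefficients

Say that a convergent sequence of coefficients $(P',h')$ on $D$ *matches on* an open set $U'\subset U$ if:

* it equals $(P,h)$ on $U'\cap D$, and its limit metric is conformal to the limit of $g$;
* $c_k'\approx c_k$ for all $k$ and all moving configurations based in $U'$.

Here $c_k'$ is computed by the local formulas of §3, from the same data on the $\Sigma_j$. By Proposition 9, $(\tilde P,\tilde h)$ matches on $U$. Two operations preserve matching.

1. *A convergent gauge transformation that is trivial on $U'$, with $\Phi\to\mathrm{id}$.* After the change of variables, the incoming amplitudes, and the amplitudes $e_k$ when $m=2$, are divided by $b$. The outgoing amplitude times the volume density is divided by $a$. The integral in (3.6) is unchanged.

2. *Replacing the coefficients by $\approx$ ones, unchanged on $U'$.* Each $c_k$ is obtained by solving finitely many differential equations along characteristics, locating a nondegenerate critical point, and taking finitely many derivatives. It is therefore locally Lipschitz in a finite $C^N$ norm of the coefficients.

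Apply the gauge $(\Phi,\omega,1)$ of Proposition 10, and then replace the resulting metric by $g$. We obtain a sequence matching on $U_1$ of the form
$$P'=P+Y+W,\qquad h'=e^\rho h .$$
Here $Y$ is a vector field and $W,\rho$ are real functions, all vanishing on $U_1\cap D$. The ratio $h'/h$ is positive because $D$ is connected.

### 7.1. The first order term and the nonlinearity

For a segment with its future orientation, put $Y[\sigma]=-\frac12\int_\sigma Y^\flat$. By (3.1), adding $Y$ multiplies $\alpha_{j,0}(q)$ by $e^{Y[\sigma_j]}$. This includes $j=0$, where transposition and the direction of transport each reverse a sign. So (3.4) gives
$$(1+\kappa)\rho(q)+\sum_{j=0}^3\ell_jY[\sigma_j]\approx0. \tag{7.1}$$

Let $\sigma,\sigma'$ be incoming at $q$ with distinct directions, and choose an outgoing $\sigma_0$ with a third direction. In the notation of (2.3), let $\sigma,\sigma'$ have directions $X(0),X(r')$. Choose $\sigma_2,\sigma_3$ with directions $X(r_2),X(r_3)$, for small distinct nonzero $r_2,r_3$. Use (7.1) with $\sigma_1=\sigma$ and with $\sigma_1=\sigma'$, and subtract. This gives $Y[\sigma]\approx Y[\sigma']$. Comparing with a third segment removes the assumption of distinct directions.

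The local functions $y\mapsto Y[\sigma(y)]$ are therefore $\approx$ on overlaps. Those built from short segments in $U_1$ vanish. A partition of unity gives a convergent function $\zeta$ on $D$, zero on $U_0\cap D$, such that $\zeta(q)\approx Y[\sigma]$ for all moving incoming segments based in $U_1$.

Differentiating along $\sigma$ gives $d\zeta(X)\approx-\frac12g(Y,X)$. Incoming tangents span the tangent space, so $Y+2\nabla\zeta\approx0$.

The gauge $(\mathrm{id},e^{-\zeta},e^{\zeta})$ replaces $Y$ by $Y+2\nabla\zeta$. After applying it, we may take $Y=0$, with matching on $U_0$. Then (7.1) shows that the new $\rho$ is $\approx0$. We are left with a sequence $(P+W,h)$ that matches on $U_0$.

### 7.2. The potential

Fix a moving outgoing segment $\sigma_0$ at $q$, with tangent $X_0$. Choose an incoming tangent $X_1$ with a distinct direction, normalized by $g(X_0,X_1)=-\frac12$, and a vector $Z$ as in (2.3). All segments are based in $U_0$. Fix $\eta>0$ so small that each $X(r)$ with $|r|\le2\eta$ is tangent to a moving incoming segment.

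Let $W[r]$ be the integral of $W$ over that segment, in the affine parameter with velocity $X(r)$ at $q$. Define $W_{\rm out}$ in the same way for $\sigma_0$ and $X_0$.

For distinct $r_1,r_2,r_3$, identity (2.3) gives a configuration with
$$\xi_0^\sharp=-X_0,\qquad \xi_j^\sharp=\frac{X(r_j)}{\ell_j\pi_j}\quad(j=1,2,3).$$
By (3.1), adding $W$ changes $\alpha_{j,1}$ by $R_j\alpha_{j,0}$, where $2\nabla\varphi_j(R_j)=-W$ and $R_j=0$ on $\Sigma_j$. The integral curves of $\nabla\varphi_j$ are affinely parametrized geodesics. Hence
$$R_0(q)=-\tfrac12W_{\rm out},\qquad R_j(q)=-\tfrac12\ell_j\pi_jW[r_j].$$
Now (3.5) gives $W_{\rm out}+\sum_{j=1}^3\ell_j^2\pi_jW[r_j]\approx0$. Averaging over the cyclic permutations of $r_1,r_2,r_3$, we find
$$\eta^{-2}\sum_{j=1}^3\pi_jW[r_j]\approx z,\qquad z:=-\frac{3W_{\rm out}}{(2+\ell_3^2)\eta^2}. \tag{7.2}$$

Put $y_0=W[0]$, $y_1=W[\eta]+W[-\eta]$ and $y_2=W[2\eta]+W[-2\eta]$. Apply (7.2) to the triples below. In the last two rows, add the relations for the triple and its negative.

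| $(r_1,r_2,r_3)/\eta$ | relation | multiplier |
|---|---|---|
| $(-1,0,1)$ | $-y_0+2y_1\approx z$ | $28$ |
| $(-2,0,2)$ | $-4y_0+8y_2\approx z$ | $13$ |
| $\pm(0,1,2)$ | $4y_0-y_1+2y_2\approx2z$ | $2$ |
| $\pm(-1,0,2)$ | $-4y_0+3y_1+6y_2\approx2z$ | $-18$ |

With these multipliers the left sides sum to zero and the right sides sum to $9z$. Thus $W_{\rm out}\approx0$ for every moving outgoing segment based in $U_0$. Moving $q$ along the ray and differentiating gives $W(q)\approx0$. Hence $W\approx0$ on $D$.

Collecting the gauges, with $b=e^\zeta$ and $a=\omega/b$, we have proved
$$a(\Phi^*\tilde P)b\approx P,\qquad ab^m\Phi^*\tilde h\approx h\qquad\text{on }D. \tag{7.3}$$

## 8. Proofs of the main results

**Proof of Theorem 1.** By §2.1 we may assume (2.2). Suppose that the conclusion fails for some $\theta,k,U_0$. Then there are pairs approaching $\mathcal K$, with $\delta_\nu\to0$, for which it fails with $C=\nu$. Pass to a subsequence converging to a pair in $\mathcal K$, and apply §§5–7.

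Choose an open $\Omega\Subset D$ containing the limit diamond $\mathbb D$, and undo the identification by $\Psi$. The maps $\Phi$ converge to $\Psi$ in $C^\infty$ near $\bar\Omega$. So for large $\nu$ they embed $\Omega$, with uniformly bounded inverses, and their images contain a fixed neighbourhood of $\Psi(\mathbb D)=\tilde{\mathbb D}$.

By (G2), the diamonds of $g_\nu$ and $\tilde g_\nu$ lie in $\Omega$ and $\Phi(\Omega)$ for large $\nu$. The gauges converge and are trivial on $U_0\cap\Omega$. Thus (7.3) gives the conclusion with a constant independent of $\nu$, a contradiction. ∎

If $L=\tilde L$, apply §§5–7 to a constant sequence with any $\delta_\nu\to0$, and pass to the limit in (7.3). This gives exact gauge equivalence on $D$.

**Proof of Corollary 2.** By the same contradiction argument, it suffices to consider sequences.

(a) We have $\Phi^*\tilde g\approx\omega g$ and $\omega\Box_{\omega g}=\Box_g+\frac{d-2}2\nabla\log\omega$. The first order terms in (7.3) therefore give
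$$\nabla\big(2\log b+\tfrac{d-2}2\log\omega\big)\approx0.$$
Since $D$ is connected and $b=\omega=1$ near $\mu$, we get $b\approx\omega^{-(d-2)/4}$. The nonlinear terms give
$$1\approx\omega b^{m-1}\approx\omega^{1-(m-1)(d-2)/4}.$$
The exponent is nonzero by hypothesis. Hence $\omega,a,b\approx1$, and (7.3) gives the claim.

(b) Take $\Psi=\Phi=\mathrm{id}$ and $\omega=1$. Then $Y=0$ and $\zeta=0$ in §7, so $a=b=1$. ∎

**Proof of Corollary 3.** Choose $U'\Subset U$ containing $\mu$ and $\bar U_0$, and $\chi\in C_c^\infty(U)$ equal to one on $U'$. Embed a neighbourhood of $\operatorname{supp}\chi$ in a closed Riemannian $d$-manifold, with real orthonormal Laplace eigenfunctions $\phi_i$. Put $\psi_i=c\,i^{-A}\chi\phi_i$, with $c,A$ chosen so that $\|\psi_i\|_{C^s}\le\varepsilon/n$.

By Weyl's law, there is $s'$ such that every $f\in C_c^\infty(U')$ has an expansion $f=\sum f^i\psi_i$ with
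$$\sum_i i^K|f^i|\le C\|f\|_{C^{s'}}.$$

Put $\delta'=\delta+N^{-K}$. For indices at most $N$, the function
$$F(z)=\int\psi_{i_0}(L-\tilde L)\big(z(\psi_{i_1}+\dots+\psi_{i_r})\big)\,dV_g$$
has uniformly bounded derivatives of every order on $[0,1]$, and $|F(j/N)|\le\delta$. Lagrange interpolation on $K$ neighbouring nodes gives $|F|\le C\delta'$ on $[0,1]$. By (2.1) and polarization,
$$|(T-\tilde T)(\psi_{i_0},\dots,\psi_{i_n})|\le C(\delta')^{\theta'}$$
for any $\theta'<1$, when all indices are at most $N$. The remaining entries are uniformly bounded, so they contribute at most $CN^{-K}\prod\|f_j\|_{C^{s'}}$.

Thus (2.2) holds on $U'$, with $s'$ in place of $s$ and $C(\delta')^{\theta'}$ in place of $\delta$. This is all that the proof of Theorem 1 uses. ∎

**Proof of Proposition 4.** Take Minkowski space, with $P=\Box$ and $h=\tilde h=1$. Let $U$ be a thin neighbourhood of a piece $\mu$ of the time axis. Choose $0\neq\chi\in C_c^\infty(\operatorname{int}\mathbb D\setminus\bar U)$ and put
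$$v_j=e^{-j}\chi\cos(jx^1).$$
These functions tend to zero in $C^\infty$, so each family below, together with its limit, is compact. The difference $w=u-\tilde u$ of the solutions satisfies $\Box w+pw=(\tilde P-P)\tilde u$, where $p=\sum_{i<m}u^i\tilde u^{m-1-i}$ is uniformly bounded.

First take $\tilde P=\Box+v_j\partial_2$. Energy estimates give (1.1) with $\delta=Ce^{-j}$. Under $P\mapsto aPb$, the one-form $B^\flat$ changes by an exact form. So (1.2) with $\theta=1$ and $k=2$ would give $|\Phi^*d\tilde B^\flat|\le Ce^{-j}$ on $\Omega$. The bound on $\Phi^{-1}$ would then give $|d\tilde B^\flat|\le Ce^{-j}$ on $\operatorname{supp}\chi$. This is false for large $j$, since $d\tilde B^\flat=dv_j\wedge dx^2$ has size comparable to $je^{-j}$.

Next take $\tilde P=\Box+v_j$. We can write $v_j\tilde u=\partial_1F_1+F_2$ with $\|F_1\|_{L^2}+\|F_2\|_{L^2}\le Ce^{-j}/j$. The operator $G$ gains one derivative and commutes with $\partial_1$. With Grönwall's inequality, this gives (1.1) with $\delta=Ce^{-j}/j$. But $\|\tilde V-V\|_{C^0}$ is comparable to $e^{-j}$. ∎
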